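\documentclass{article}
\usepackage{amssymb,amsmath}

\newtheorem{thm}{Theorem}
\newtheorem{theorem}[thm]{Theorem}
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{corollary}[thm]{Corollary}
\newenvironment{proof}{\begin{trivlist}\item[]{\bf Proof} }{\hfill $\Box$ \end{trivlist}}
\newenvironment{definition}{\begin{trivlist}\item[]{\bf Definition}\em }{\end{trivlist}}
\newenvironment{remark}{\begin{trivlist}\item[]{\bf Remark} }{\end{trivlist}}

\def\Z{{\mathbb Z}}\def\Q{{\mathbb Q}}\def\C{{\mathbb C}}\def\PP{{\mathbb P}}
\def\OO{{\mathcal O}}\def\E{{\mathcal E}}\def\U{{\mathcal P}}\def\N{{\mathcal N}}
\def\D{{\mathcal D}^b}\def\M{{\mathfrak M}}
\def\Hom{\mathrm{Hom}}\def\Ext{\mathrm{Ext}}\def\NS{\mathrm{NS}}
\def\Pic{\mathrm{Pic}}\def\ch{\mathrm{ch}}

\begin{document}

\title{Twisted Fourier-Mukai transforms for Lagrangian fibrations with arbitrary singular fibres}
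\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct a twisted Fourier-Mukai transform for every Lagrangian fibration on a projective holomorphic symplectic manifold of $\mathrm{K3}^{[n]}$, generalized Kummer, or OG10 type. Nothing is assumed about the singular fibres or about sections. The kernel is a maximal Cohen-Macaulay sheaf on the fibre product. The dual fibration is a manifold of the same deformation type, divided in the Kummer case by a finite group. As corollaries, Mukai's duality extends to all fibres, including the non-reduced ones, and to Beauville-Mukai systems over non-primitive linear systems.
\end{abstract}

\section{Introduction}

The smooth fibres of a Lagrangian fibration $X\rightarrow B$ are abelian varieties, and by Mukai~\cite{mukai81} each of them is derived equivalent to its dual. This leads to the problem: {\em is there a dual fibration over the whole of $B$, with a twisted sheaf on the fibre product that extends the Poincar\'e bundle and induces a derived equivalence?\/} Sawon~\cite{sawon} solved it for a four-fold fibred by compactified Jacobians of integral genus two curves. He also raised the case of generalized Kummer varieties, whose fibres are not principally polarized.

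Most later progress rests on Arinkin's autoduality theorem for integral planar curves~\cite{arinkin}, extended to reduced curves by Melo, Rapagnetta, and Viviani~\cite{mrv}. It gives twisted equivalences for linear systems of integral curves on K3 surfaces (Addington, Donovan, and Meachan~\cite{adm}) and for their Tate-Shafarevich twists (Bottini~\cite{bottini}, Hartlieb and Shah~\cite{hs1}). Yu~\cite{yu} proved the analogue for the intermediate Jacobian fibration of a general cubic four-fold, which has OG10 type and integral fibres. Non-reduced fibres have been treated for Hilbert schemes of elliptic K3 surfaces (see Bai~\cite{bai}), and there is related work on Higgs bundles (see Toda~\cite{toda}). In the Kummer case Kim~\cite{kim} constructed a dual fibration as an orbifold.

In this paper we solve the problem for {\em all\/} Lagrangian fibrations on projective manifolds of $\mathrm{K3}^{[n]}$, generalized Kummer, and OG10 type (Theorem~\ref{main}). Let $\theta$ be the primitive polarization of the smooth fibres, and let $d$ be the divisibility in $H^2(X,\Z)$ of the hyperplane class of $B$. For every integer $c$ prime to $d$ we compactify $\Pic^{c\theta}(X/B)$ to a stack $\check X=[Y/K]$. Here $Y\rightarrow B$ is a Lagrangian fibration on a projective deformation of $X$, and the group $K$ has order $(n+1)^2$ in the Kummer case and is trivial otherwise. The Poincar\'e bundle extends to a twisted maximal Cohen-Macaulay sheaf on $X\times_B\check X$, and this sheaf induces an equivalence
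$$\D(\check X,\gamma)\cong\D(X)$$
for a gerbe $\gamma$ on $\check X$. One can always take $c=1$. When $d=1$ one can take $c=0$, as in~\cite{sawon}. The theorem also allows a topologically trivial gerbe on $X$, and fractional values of $c$.

The proof never examines a singular fibre of $X$. We find a Tate-Shafarevich twist of $X$ with a second Lagrangian fibration, general enough that its dual $Z$ is known. We then construct a family of hyperholomorphic bundles on $Z$. A vanishing theorem of Verbitsky~\cite{verb2} shows that the transforms of these bundles are Cohen-Macaulay sheaves, and their Chern characters force them to lie on fibres of the first fibration. The idea of obtaining hyperholomorphic bundles from two transverse fibrations is due to Kapustka and Kapustka~\cite{kk} and to Hartlieb and Shah~\cite{hs2}, with stability arguments of O'Grady~\cite{ogrady} and Bottini~\cite{bottini}. The method of deforming such bundles is Markman's~\cite{markman24}.

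We do not solve the problem for O'Grady's six-folds, nor for deformation types that may still be unknown.

In Section 2 we discuss twisted transforms that become equivalences after dividing by a finite group, and their behaviour under Tate-Shafarevich twists. In Section 3 we collect what we need about the three deformation types, and describe a family of self-dual fibrations in each. Section 4 contains the main construction and its corollaries.

\section{Twisted FM transforms and finite quotients}

All holomorphic symplectic manifolds in this paper are irreducible, compact K\"ahler, and of dimension $2n\geq 4$. We write $(\ ,\ )$ for the Beauville-Bogomolov form.

\subsection{Twisted sheaves}

A {\em twist\/} on $X$ is a class $a\in H^2(X,\OO)$, and an $a$-twisted sheaf is a sheaf twisted by the gerbe $\exp(a)$. Since $H^1(X,\OO)=0$, the choice of a cocycle for $a$ is immaterial. When we write $\D(X,a)$ it is understood that $X$ is projective and that $a$ is {\em rational\/}, i.e.\ the $(0,2)$-part of a rational class.

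The class $a$ trivializes its gerbe topologically. Twisted sheaves therefore have Chern characters in $H^*(X,\Q)$, which are constant in flat families, and an integral transform $\Phi$ acts on Mukai vectors by a map $\Phi^H$ (see~\cite{hust}). For a sheaf of positive rank we put $\mu=c_1/\mathrm{rank}$, with signs chosen so that $\mu^{0,2}=a$. Each $\lambda\in H^2(X,\Z)$ is the class of a unique $\lambda^{0,2}$-twisted line bundle.

We identify a transform $\Phi:\D(Y,b)\rightarrow\D(X,a)$ with its kernel $\U$ on $X\times Y$, so morphisms and direct sums of transforms are those of kernels. We write $\U_y=\Phi(\OO_y)$. The right adjoint $\Phi^R$ is also a left adjoint, as $X$ and $Y$ will have the same dimension.

\subsection{Isogenies}

Suppose that each manifold $X$ comes with a finite group $G_X$ of automorphisms acting trivially on $H^2$. Such a group deforms with $X$~\cite{ht}. We regard $g\in G_X$ as an auto-equivalence of $\D(X,a)$, whose kernel is the structure sheaf of the graph $\Gamma_g$. Thus $\Hom(g,g)=\C$, and $\Hom(g,g')=0$ for $g\neq g'$.

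\begin{definition}
A non-zero transform $\Phi:\D(Y,b)\rightarrow\D(X,a)$ is an isogeny if $\Phi^Rg\Phi$ is a direct sum of elements of $G_Y$ for every $g\in G_X$.
\end{definition}

A composition of isogenies is an isogeny.

\begin{lemma}
\label{graphs}
Let $\Phi$ and $\Phi'$ have kernels $\U$ and $\U'$ which are sheaves flat over $Y$. Suppose that $\Ext^*_X(\U_y,\U'_{y'})=0$ unless $y\in G_Yy'$. Then $\Phi^R\Phi'$ is a direct sum of sheaves $Q_g$, $g\in G_Y$, each of them zero or Cohen-Macaulay with support $\Gamma_g$.
\end{lemma}

\begin{proof}
The derived fibres of $\Phi^R\Phi'$ are ${\bf R}\Hom(\U_y,\U'_{y'})[2n]$. So it has Tor-amplitude in $[-2n,0]$ and support of codimension at least $2n$. By the acyclicity lemma it is a Cohen-Macaulay sheaf of codimension $2n$ (see Section 5 of~\cite{bm}). The elements of $G_Y$ are symplectic, so two graphs meet in codimension at least two. A Cohen-Macaulay sheaf is the direct image of its restriction to the complement of such a subset, and this gives the decomposition.
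\end{proof}

\begin{lemma}
\label{splitting}
Suppose that the kernel of $\Phi$ is a non-zero sheaf and that $\Phi^R\Phi$ is a direct sum of elements of $G_Y$. Then $\Phi\cong\bigoplus_i\Phi_0g_i$ with $g_i\in G_Y$, where
\begin{equation}
\label{monad}
\Phi_0^R\Phi_0\cong\bigoplus_{g\in K}g
\end{equation}
for a subgroup $K\subset G_Y$. Moreover $\exp(b)$ descends to a gerbe $\gamma$ on $[Y/K]$, and the kernel of $\Phi_0$ descends to the kernel of an equivalence $\D([Y/K],\gamma)\rightarrow\D(X,a)$.
\end{lemma}

\begin{proof}
Put $\Theta=\bigoplus_{g\in G_Y}\Phi g$ and $R=\mathrm{End}(\Theta)$. We first show that $R$ is semi-simple. The transform $\Theta^R\Theta$ is a sum of elements of $G_Y$, in which the identity has multiplicity space $R$. If $y$ has trivial stabilizer, adjunction gives
$$\Ext^i(\Theta\OO_y,\Theta\OO_y)=R\otimes\Ext^i(\OO_y,\OO_y).$$
Let $\eta$ generate $\Ext^{2n}(\OO_y,\OO_y)$. By Serre duality $(u,u')\mapsto\mathrm{tr}(uu'\circ\Theta(\eta))$ is a perfect pairing on $R$. The trace is cyclic and $\Theta(\eta)$ is natural in the kernel. Hence $\mathrm{tr}(u\circ\Theta(\eta))$ does not change if we replace $\Theta$ by the image of $u$, and $u$ by its restriction. Repeating this, we see that the trace vanishes when $u$ is nilpotent. So the radical of $R$ is zero.

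It follows that the indecomposable summands of $\Theta$ are simple, with no non-zero morphisms between non-isomorphic ones. Let $\Phi_0$ be an indecomposable summand of $\Phi$, and let $K=\{g\,|\,\Phi_0g\cong\Phi_0\}$. By the Krull-Schmidt theorem $\Phi_0^R\Phi_0$ is a sum of elements of $G_Y$. The multiplicity of $g$ is $\dim\Hom(\Phi_0g,\Phi_0)$, which proves~(\ref{monad}).

Choose isomorphisms $\Phi_0g\cong\Phi_0$ for $g\in K$. As $\Phi_0$ is simple, there are unique isomorphisms $g\circ g'\cong gg'$ compatible with them, and by uniqueness these are associative. So $K$ acts on the gerbe $\exp(b)$ and the kernel is equivariant. This defines $\gamma$ and a transform $\Psi:\D([Y/K],\gamma)\rightarrow\D(X,a)$. The unit $1\rightarrow\Psi^R\Psi$ pulls back on $Y\times Y$ to a map $\bigoplus_Kg\rightarrow\Phi_0^R\Phi_0$ which is non-zero on each summand, hence an isomorphism. Thus $\Psi$ is fully faithful. Both Serre functors are $[2n]$ and $\D(X,a)$ is indecomposable, so $\Psi$ is an equivalence~\cite{bridgeland}.

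Finally, let $\Phi_1$ be another indecomposable summand of $\Phi$. Since $\Psi$ is an equivalence, $\Phi_0^R\Phi_1$ is non-zero. It therefore contains some $g\in G_Y$, and then $\Phi_1\cong\Phi_0g$.
\end{proof}

\subsection{Abelian fibrations}

Let $\pi:X\rightarrow B=\PP^n$ be a Lagrangian fibration with $X$ projective, and let $f=c_1(\pi^*\OO(1))$. The map $\pi$ is flat. For a smooth fibre $X_t$, the monodromy invariant part of $H^2(X_t,\Q)$ is spanned by an ample class $\theta$. We normalize it by $\lambda|_{X_t}=(\lambda,f)\theta$ for $\lambda\in H^2(X,\Q)$.

\begin{definition}
Let $X\rightarrow B$ and $Y\rightarrow B$ be projective Lagrangian fibrations with rational twists $a$ and $b$. A Poincar\'e sheaf of slope $c\in\Q$ is a twisted maximal Cohen-Macaulay sheaf $\U$ on $X\times_BY$ such that
\begin{enumerate}
\item its transform $\D(Y,b)\rightarrow\D(X,a)$ satisfies~{\rm (\ref{monad})} for a subgroup $K\subset G_Y$ acting over $B$,
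\item $\ch(\U_y)$ is a multiple of $f^n\exp(\lambda)$, where $(\lambda,f)=c$.
\end{enumerate}
\end{definition}

Such a sheaf is flat over $X$ and over $Y$, because these are smooth. By Lemma~\ref{splitting} it induces an equivalence with $[Y/K]$.

\begin{lemma}
\label{general_fibre}
For general $t\in B$ the group $K$ acts freely on $Y_t$, and $\U$ identifies $Y_t/K$ with the moduli space of simple semi-homogeneous bundles on $X_t$ with $\mu=c\theta$. If $c\theta$ is integral then this space is $\Pic^{c\theta}X_t$.
\end{lemma}

\begin{proof}
The group $K$ commutes with the Hamiltonian flows of functions on $B$. So it acts on smooth fibres by translations, and freely on a general one. For $y\in Y_t$ the sheaf $\U_y$ is locally free on $X_t$, and $\Ext^i_X(\U_y,\U_y)=\Lambda^iT_yY$. Hence $\U_y$ is simple, and $H^1(X_t,{\mathcal E}nd\,\U_y)=\ker(T_yY\rightarrow T_tB)$ has dimension $n$. By Mukai~\cite{mukai78} it is semi-homogeneous. Its slope is monodromy invariant, so equals $c\theta$. Again by~\cite{mukai78}, the simple semi-homogeneous bundles of this slope form a torsor over an $n$-dimensional abelian variety. By~(\ref{monad}), $Y_t/K$ injects into this torsor.
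\end{proof}

We next recall Tate-Shafarevich twists. A one-form $\xi$ on a Stein open set $U\subset B$ is dual to a vertical vector field on $X_U$, whose flow at time one we call $\tau_\xi$. Contraction of this field with an ample class gives Matsushita's isomorphism $\Omega^1_B\cong R^1\pi_*\OO$~\cite{matsushita05}. In particular every vertical field arises from a one-form, and by exponentiation $\xi$ also defines a line bundle $\N_\xi$ on $X_U$. The operations $\tau_\xi^*$ and $\otimes\N_{\xi'}$ commute up to isomorphism.

Fix a cocycle $\xi_{ij}$ generating $H^1(B,\Omega^1_B)$. Regluing $X$ by $\tau_{u\xi_{ij}}$, $u\in\C$, gives its {\em Tate-Shafarevich twists\/}. They are K\"ahler, and their periods fill out the line $\sigma+\C f$, where $\sigma$ is the period of $X$~\cite{markman14,ar,sv}. On each of them $H^2(\OO)=H^1(B,R^1\pi_*\OO)$, so the gerbes $\exp(a)$ are those defined by the line bundles $\N_{u'\xi_{ij}}$, $u'\in\C$. The following extends constructions in~\cite{dp,bottini,hs1,yu}.

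\begin{proposition}
\label{twisting}
Let $\U$ be a Poincar\'e sheaf for $(X,a)$ and $(Y,b)$, with transform $\Phi$. Let $X'$ be a projective Tate-Shafarevich twist of $X$, with a rational twist $a'$. Then there is a projective Tate-Shafarevich twist $Y'$ of $Y$, a rational twist $b'$, and a Poincar\'e sheaf $\U'$ for $(X',a')$ and $(Y',b')$ with the same Chern character and the same group $K$.

If $X=Y$, and $\U$ is symmetric and $\Phi$ commutes with $G_X$, then the transform of $\U'$ and its adjoint are isogenies.
\end{proposition}

\begin{proof}
Let $\mathcal T$ be the sheaf on $B$ associated to $U\mapsto\Ext^1_{X_U\times Y_U}(\U,\U)$. By adjunction it is computed by $\Ext^1(1,\Phi^R\Phi)$. The elements $g\neq 1$ do not contribute, as their fixed loci have codimension at least two. Thus
$${\mathcal T}=\pi_*T_Y\oplus R^1\pi_*\OO_Y.$$
Differentiating $\tau_\xi^*$ and $\otimes\N_\xi$ gives two maps $(\Omega^1_B)^{\oplus 2}\rightarrow\mathcal T$, one for $X$ and one for $Y$. The map for $Y$ is an isomorphism onto the kernel of ${\mathcal T}\rightarrow T_B$. The map for $X$ lands in this kernel, since these operations do not change the fibre that supports $\U_y$. As $\Omega^1_B$ is simple, the two maps differ by a constant matrix.

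So to $(u_1,u_2)\in\C^2$ there corresponds linearly a pair $(u_3,u_4)$ such that
$$(\tau_{u_1\xi}\times\tau_{u_3\xi})^*\U\otimes(\N_{u_2\xi}\boxtimes\N_{u_4\xi})\cong\U$$
holds to first order in $u$, for every local one-form $\xi$. These operations form a group, so the Kodaira-Spencer class of the left-hand side vanishes identically. The isomorphism therefore holds for all $u$, holomorphically in $u$.

Apply this to the $\xi_{ij}$. The resulting isomorphisms satisfy the cocycle condition up to automorphisms of $\U$, i.e.\ up to a class in $H^2(B\times\C^2,\OO^*)=0$. We obtain a flat family of twisted sheaves over $\C^2$, in which every pair $(X',a')$ occurs. Locally over $B$ each member $\U'$ is isomorphic to $\U$. Hence it is maximal Cohen-Macaulay, and $\Phi'^R\Phi'$ is a sum of line bundles on the graphs $\Gamma_g$, $g\in K$. These have $c_1=0$ by continuity, so they are trivial.

Now let $X'$ be projective and $a'$ rational. Take an $a'$-twisted vector bundle $V$ and an ample line bundle $L$. For large $m$ the direct image of $\U'\otimes V^\vee\otimes L^m$ on $Y'$ is a non-zero twisted vector bundle, so $b'$ is rational. By Riemann-Roch its slope on a general fibre has the form $(c_0-c_1/m+O(m^{-2}))\theta$ with $c_1\neq 0$. Comparing two values of $m$ gives a class in $\NS(Y')$ that is not orthogonal to the fibre class $f$. So $\NS(Y')$ contains a class of positive square, and $Y'$ is projective by Huybrechts' criterion.

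Under the last hypotheses, $\Phi^Rg\Phi$ and $\Phi g\Phi^R$ are sums of distinct elements of $G_X$. Choose the cover and the cocycle to be $G_X$-invariant. The local argument just used for $\Phi'^R\Phi'$ then gives the same formulae for $\Phi'$.
\end{proof}

\section{Holomorphic symplectic manifolds}

From now on all manifolds have one of the types $\mathrm{K3}^{[n]}$, $\mathrm{Kum}_n$, or OG10. For these types respectively we put
$$q=n-1,\ n+1,\ 1\qquad\mbox{and}\qquad\chi=1,\ n+1,\ 1.$$

\subsection{Periods and automorphisms}

The lattice $\Lambda\cong H^2(X,\Z)$ is even and contains three orthogonal hyperbolic planes. The {\em divisibility\/} of $\lambda$ is the positive generator of $(\lambda,\Lambda)$. For a primitive isotropic vector it divides $q$. Fix a component $\M$ of the moduli space of marked manifolds. We will use the following known facts.

\medskip\noindent
(a) The period map of $\M$ is surjective, and two members with the same period and a common K\"ahler class are isomorphic~\cite{markman11}. There is a monodromy invariant set of {\em wall classes\/} $w\in\Lambda$, and a constant $C$ with $-C\leq w^2<0$ for all of them. The K\"ahler cone of $X\in\M$ is one of the chambers cut out of the positive cone by the wall classes in $\NS(X)$~\cite{av}.

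\medskip\noindent
(b) For $h$ isotropic and $v\perp h$, the Eichler transvection
$$E(h,v):\lambda\mapsto\lambda+(\lambda,h)v-(\lambda,v)h-\tfrac12v^2(\lambda,h)h$$
is a monodromy operator~\cite{markman11,markman23,onorati}. These transvections generate a group that is transitive on primitive vectors of given square and given class in the discriminant group~\cite{ghs}. In particular it is transitive on vectors of divisibility one and given square, and it moves any vector into the orthogonal complement of a given hyperbolic plane.

\medskip\noindent
(c) The normal base of a Lagrangian fibration is $\PP^n$, and $f$ is primitive. The class $\theta$ is integral, with $\int_{X_t}\theta^n=\chi\,n!$ (see~\cite{markman14,matsushita17,mo,wieneck}).

\medskip\noindent
(d) For Kummer type let $G_X\cong(\Z/(n+1))^4$ be the deformation of the group of translations of a generalized Kummer variety. For the other types let $G_X$ be trivial. A translation of order $l>1$ has fixed locus of codimension $2(n+1)(1-1/l)\geq 4$.

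No element of $G_X$ acts on the base of a Lagrangian fibration as a reflection. Indeed, the fibration deforms to one whose base is a linear system $|H|$ on an abelian surface~\cite{wieneck}, and there $G_X$ acts through translations preserving $H$~\cite{kim}. The theta group permutes the eigenspaces of such a translation in $H^0(H)$ transitively, so they all have the same dimension.

\medskip\noindent
(e) Let $\widetilde H(X)=\Q\alpha\oplus H^2(X,\Q)\oplus\Q\beta$, where $\alpha$ and $\beta$ are isotropic, orthogonal to $H^2$, and $(\alpha,\beta)=-1$. The Looijenga-Lunts-Verbitsky algebra ${\mathfrak g}(X)=\mathfrak{so}(\widetilde H(X))$ acts on $H^*(X,\Q)$. Cup product with $\mu\in H^2$ is the element $x\mapsto(\mu,x)\beta-(\beta,x)\mu$, so $\exp(\mu)\alpha=\alpha+\mu+\frac12\mu^2\beta$. The subring generated by $H^2$ is an irreducible submodule of multiplicity one. It embeds in $\mathrm{Sym}^n\widetilde H(X)$, preserving the pairings up to a constant, in such a way that
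\begin{equation}
\label{powers}
[\mathrm{pt}]=\frac{\beta^n}{\chi},\qquad\exp(\mu)=\frac{(\exp(\mu)\alpha)^n}{n!},\qquad f^n\exp(\lambda)=(f+(\lambda,f)\beta)^n
\end{equation}
for isotropic $f$ (see Section 3 of~\cite{taelman}).

\medskip
We say that $\Phi$ is {\em governed\/} by an isometry $\psi:\widetilde H(Y)\rightarrow\widetilde H(X)$ if $\Phi^H\circ\xi=\psi\xi\psi^{-1}\circ\Phi^H$ for all $\xi\in{\mathfrak g}(Y)$. Then $\Phi^R$ is governed by $\psi^{-1}$. If moreover $\Phi^R\Phi$ is a sum of $k$ elements of $G_Y$, then $\Phi^H$ multiplies the Mukai pairing on the subring generated by $H^2$ by $k$. By Schur's lemma, on this subring
\begin{equation}
\label{schur}
\Phi^H=\pm\sqrt{k}\;\mathrm{Sym}^n\psi.
\end{equation}

\subsection{Hyperholomorphic bundles}

Fix a hyperk\"ahler metric on a holomorphic symplectic manifold, or on a product of two. We call a twisted vector bundle {\em hyperholomorphic\/} if it has a compatible unitary connection whose curvature has harmonic trace and $SU(2)$-invariant trace-free part (the usual term is projectively hyperholomorphic). It is then a $\mu^{0,2}$-twisted holomorphic bundle for every complex structure of the twistor family.

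\begin{theorem}[Verbitsky~\cite{verb1,verb2}]
\label{verbitsky}
Let $\omega$ be the K\"ahler class.
\begin{enumerate}
\item A twisted bundle $E$ is hyperholomorphic if and only if it is $\omega$-polystable and $c_2({\mathcal E}nd\,E)$ is $SU(2)$-invariant.
\item If $V$ is hyperholomorphic with $c_1(V)=0$, then its holomorphic sections are parallel and $\dim H^i(V)$ is constant in the twistor family.
\item If the manifold is irreducible, and $V$ is untwisted and hyperholomorphic with $(c_1(V),\omega)<0$, then $H^i(V)=0$ for $i<n$.
\end{enumerate}
\end{theorem}

\begin{remark}
For twisted bundles, (1) follows by applying~\cite{verb1} to ${\mathcal E}nd\,E$, with the Hermite-Einstein metric of~\cite{wang}. In~\cite{verb2}, (3) is stated when $\mu(V)$ is integral, but the proof does not use this. Namely, the curvature is $F_0$ plus a constant multiple of $\omega$, with $F_0$ invariant. Regard $(0,i)$-forms as spinors. Then twice the Dolbeault Laplacian is $\nabla^*\nabla+F_0\cdot{}+\lambda(i-n)$, where $\lambda<0$. The first two terms commute with the parallel $SU(2)$-action on spinors, which contains an element exchanging the degrees $i$ and $2n-i$. So the operator in degree $i<n$ is conjugate to the one in degree $2n-i$ plus the positive constant $2\lambda(i-n)$.
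\end{remark}

We call $E$ {\em modular\/} if $c_2({\mathcal E}nd\,E)$ is invariant under $\mathfrak{so}(H^2)$. The next lemma is a form of O'Grady's theory of suitable polarizations~\cite{ogrady}.

\begin{lemma}
\label{suitable}
Let $Z\rightarrow B$ be a projective Lagrangian fibration, $\omega$ an ample real class, and $\omega_\delta=f+\delta\omega$. Let $E$ be a twisted bundle on $Z$.
\begin{enumerate}
\item Suppose that $E$ is equivariant for a subgroup $K\subset G_Z$, and that every invariant subsheaf $E'$ of intermediate rank has $(\mu(E')-\mu(E),f)<0$. Then $E$ is $\omega_\delta$-polystable for all small $\delta>0$.
\item Suppose that $E$ is modular and $\omega_{\delta_0}$-polystable, and that $\omega_{\delta_0}^\perp\cap\NS(Z)=0$. If $\delta_0$ is smaller than a positive bound depending only on $\ch(E)$ and $(f,\omega)$, then $E$ is $\omega_\delta$-polystable for $0<\delta\leq\delta_0$.
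\end{enumerate}
\end{lemma}

\begin{proof}
Up to a positive factor, the $\omega_\delta$-slope is $(\mu,\omega_\delta)$. In (1), the numbers $(\mu(E')-\mu(E),f)$ have bounded denominators and the numbers $(\mu(E'),\omega)$ are bounded above. So for small $\delta$ all these subsheaves have smaller slope than $E$. The Harder-Narasimhan filtration and the socle are invariant, so $E$ is polystable.

In (2), all stable summands of $E$ have the same $\mu$. Suppose that one of them first ceases to be stable at $\delta_1<\delta_0$. Then $E$ is $\omega_{\delta_1}$-semi-stable, and it has a saturated subsheaf $E'$ for which $\xi=c_1({\mathcal H}om(E,E'))$ satisfies $(\xi,\omega_{\delta_1})=0>(\xi,\omega_{\delta_0})$. Thus $(\xi,f)\geq 1$, and the Hodge index theorem gives
$$-\xi^2\geq\frac{\omega_{\delta_1}^2}{(f,\omega_{\delta_1})^2}\geq\frac{2}{\delta_1(f,\omega)}.$$
On the other hand, since $E$ is modular, the Bogomolov inequalities for $E'$ and $E/E'$ bound $-\xi^2$ in terms of $\ch(E)$ alone (Section 3 of~\cite{ogrady}). This is a contradiction for small $\delta_0$.
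\end{proof}

\subsection{Three self-dual families}

\begin{proposition}
\label{models}
In each deformation type there is a smooth connected algebraic family of Lagrangian fibrations $X\rightarrow B$, with fibre class $e=c_1(\pi^*\OO(1))$, with the following properties.
\begin{enumerate}
\item There is an isotropic $h\in\Lambda$ with $(e,h)=1$. With $N=\langle e,h\rangle^\perp$, there is $\nu\in N_\Q$ such that $(\nu,N)\subset q\Z$ and the family dominates the period domain of $\langle e,h+\nu\rangle^\perp$.
\item There is a flat family of untwisted symmetric Poincar\'e sheaves of slope zero on $X\times_BX$, whose transforms commute with $G_X$. On a general fibre they are pulled back from the Poincar\'e bundle by the polarization $\pm\theta$.
\end{enumerate}
\end{proposition}

\begin{proof}
For OG10 take the intermediate Jacobian fibrations of general cubic four-folds~\cite{lsv}. Here $e$ and the theta divisor span a hyperbolic plane, so $\nu=0$. Part (2), with $K$ trivial, is Yu's theorem (Theorems 0.1, 0.2, and 0.6 of~\cite{yu}).

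For the other types let $(S,H)$ be a general primitively polarized K3 or abelian surface with $H^2=2q$. All curves in $B=|H|$ are integral. Let $J\rightarrow B$ be their compactified Jacobian of degree zero. Arinkin~\cite{arinkin} extends the Poincar\'e bundle to a symmetric maximal Cohen-Macaulay sheaf $\overline{\U}$ on $J\times_BJ$ which induces an equivalence. For a K3 surface take $X=J$.

For an abelian surface take $X=\Sigma^{-1}(0)$, where $\Sigma:J\rightarrow S$ is the sum map. This has Kummer type~\cite{yoshioka}. Let $\U$ be the restriction of $\overline{\U}$ to $X\times_BX$ (compare~\cite{gs} for Hitchin systems). Tensor product gives an \'etale cover $X\times\hat S\rightarrow J$, whose group $K\cong(\Z/(n+1))^2$ is the kernel of the symmetric isogeny $\hat S\rightarrow J_t\rightarrow S$. Arinkin's theorem of the square gives
$$\overline{\U}_{y\otimes\xi}\cong\overline{\U}_y\otimes\Sigma^*\xi^{\pm1},$$
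in families of $y\in J$ and $\xi\in\hat S$. So the pull-back of $\overline{\U}$ to the cover in both variables is the exterior product of $\U$ with a line bundle on $\hat S\times\hat S$. Hence $\U$ is maximal Cohen-Macaulay, and it is $K$-invariant in each variable. The direct image of the structure sheaf of the cover is $\bigoplus_{\xi\in K}\Sigma^*\xi$, so for $y,y'\in X$
$$\Ext^*_X(\U_y,\U_{y'})\otimes H^*(\hat S,\OO)\cong\bigoplus_{\xi\in K}\Ext^*_J(\overline{\U}_y,\overline{\U}_{y'\otimes\xi}).$$
This vanishes unless $y\in Ky'$. By Lemma~\ref{graphs}, and Mukai's theorem on the smooth fibres, $\Phi^R\Phi$ is a sum of line bundles on the graphs $\Gamma_g$, $g\in K$. By $K$-invariance each of them has non-zero maps to and from $\OO_{\Gamma_g}$, so it is trivial. The group $G_X$ is generated by $K$ and the translations of $S$ preserving $H$~\cite{kim}. The latter act on the family of curves, so they commute with $\Phi$. In both cases the restriction of the principal polarization to $X_t$ has degree $\chi\,n!$, so it equals $\theta$. This proves (2).

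For (1), $H^2(X,\Z)$ is the orthogonal complement of $(0,H,-q)$ in the Mukai lattice~\cite{yoshioka}, and up to sign $e=(0,0,-1)$. Write $H=\ell_1+q\ell_2$ in a hyperbolic plane and take $h=(1,-\ell_1,0)$. Then $N\cong H^\perp$. The algebraic class $(2,-H,0)$ gives $\nu=\frac12(\ell_1-q\ell_2)$, and $(\nu,H^\perp)=q\Z$. Dominance follows from the local Torelli theorem for $S$.
\end{proof}

We call the members of this family {\em models\/}. We fix $e,h,N,\nu$, mark the models continuously over the universal cover of the parameter space, and let $\M$ be the component containing them.

\begin{lemma}
\label{psi}
For every model, $\Phi^R$ is governed by one and the same isometry $\psi$. There are a sign $\epsilon$ and a class $\mu_0\in\Lambda_\Q$, with $(\mu_0,e)=0$ and $(\mu_0,N)\subset\Z$, such that for $x\in N$
$$\psi(\beta)=\epsilon e,\qquad\psi(e)=-\epsilon\beta,\qquad\psi(h)=\epsilon\exp(\mu_0)\alpha,$$
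$$\psi(x)=x-(\nu,x)(e+\epsilon\beta).$$
\end{lemma}

\begin{proof}
We follow Taelman~\cite{taelman}, whose results apply directly when $K$ is trivial. By~(\ref{monad}), symmetry, and the codimension bound in (d), both natural maps $HH^2(X)\rightarrow\Ext^2(\U,\U)$ are isomorphisms. If two classes have the same image, then $\Phi$ intertwines their actions on Hochschild homology (see Section 6 of~\cite{at}). It also preserves the Hochschild degree, so it intertwines the $\mathfrak{sl}_2$-triples attached to general such classes. By Section 2 of~\cite{taelman} these triples generate ${\mathfrak g}(X)_\C$. The pairs of elements intertwined by $\Phi^H$ therefore form a rational subalgebra of ${\mathfrak g}(X)\times{\mathfrak g}(X)$ which surjects onto both simple factors. It is a proper subalgebra because $\Phi^H[\mathrm{pt}]\neq 0$, so it is the graph of an automorphism. As $\dim\widetilde H\neq 8$, the inverse automorphism is conjugation by a rational similitude $\psi$.

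Since $\Phi^H$ is constant in the family, so is $\psi$, and it preserves the period line of every model. So it is a scalar on $\langle e,h+\nu\rangle^\perp\subset\Lambda_\Q$. We scale it to be the identity there. It is then an isometry fixing $x-(\nu,x)e$ for $x\in N$.

Both $\Phi^H$ and $(\Phi^R)^H$ send the class of a point to $\pm e^n$. By~(\ref{powers}), $\psi(\beta)=\epsilon e$ and $\psi(e)=\epsilon'\beta$ for rational $\epsilon,\epsilon'$. As $\Phi^H$ commutes with multiplication by $e$, we have $\epsilon\epsilon'=-1$. Modulo $\langle e,\beta\rangle^\perp$ it follows that $\psi(h)\equiv\epsilon\alpha$ and $\psi(\alpha)\equiv-h/\epsilon$. Hence $(\Phi^R)^H\exp(h)$ restricts on a general fibre to a multiple of $\exp(-\theta/\epsilon^2)$. By Mukai's formula~\cite{mukai81} it is a multiple of $\exp(-\theta)$, so $\epsilon=\pm1$.

The isotropic vector $\psi(h)$ therefore has the stated form. Pairing it with $\psi(e)$ and $\psi(x)$ gives $(\mu_0,e)=0$ and $(\mu_0,x)=-\epsilon(\nu,x)$.
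\end{proof}

Suppose that $e$ is nef on $X\in\M$. The image of the period in $(e^\perp/e)_\C=N_\C$ is called the {\em reduced period\/}, and lies in a fixed connected type IV domain. The period map of the family of models is algebraic and dominant, so its monodromy group is arithmetic. By Baily-Borel there is a non-zero modular form $F$ such that every point where $F\neq 0$ is the reduced period of a marked model.

\begin{definition}
A projective $X\in\M$ is good if $e$ is nef, no wall class in $\NS(X)$ is orthogonal to $e$, and $F$ does not vanish at the reduced period.
\end{definition}

\begin{corollary}
\label{good}
If $X$ is good then $e$ is the fibre class of a Lagrangian fibration. There is a Poincar\'e sheaf of slope zero for $(X,0)$ and some $(Z,b)$, where $Z\in\M$ also has fibre class $e$. Its transform $\Phi$ and the adjoint $\Phi^R$ are isogenies, and $\Phi^R$ is governed by $\psi$.
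\end{corollary}

\begin{proof}
Some Tate-Shafarevich twist $X'$ of a model has the same period as $X$. As $e$ is nef on both, a wall class separating their K\"ahler cones would be orthogonal to $e$. So $X\cong X'$ by (a), and we apply Proposition~\ref{twisting}.
\end{proof}

\section{Derived equivalences}

\subsection{A second fibration}

Tate-Shafarevich twists do not change the fibres, and deformations do not change the divisibility of $f$. So we cannot expect to make a given fibration good. We make a second fibration good instead.

\begin{proposition}
\label{second}
Let $X\rightarrow B$ be a projective Lagrangian fibration whose class $f$ has divisibility $d$, and let $m$ be a positive integer. Then some Tate-Shafarevich twist of $X$ has a marking for which it is good and
$$f=kh+x,$$
where $k$ is a positive multiple of $m$, and $x\in N$ is isotropic of divisibility $d$.
\end{proposition}

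\begin{proof}
Let $\sigma$ be the period and $W=\NS(X)\cap f^\perp$. This lattice is the same for all Tate-Shafarevich twists, and $W/\Z f$ is negative definite. By (b) we can choose the marking so that $f\in N$. Then $h\notin W$, and we normalize $(\sigma,h)=1$.

We may assume that $(\sigma,e)\notin\Q$. Otherwise, as $\sigma$ is not real on $f^\perp$, some $v\in N\cap f^\perp$ has $(\sigma,v)\notin\Q$, and we change the marking by $E(h,v)^{-1}$. Now $W\cap\langle e,h\rangle=0$. Let $j$ be the largest integer dividing the image of $e$ in $\Lambda/W$.

Let $W_0$ be the set of non-zero $w\in W$ with $w^2\geq-j^2C$. It is finite modulo $\Z f$. Choose an ample class $\omega$ on $X$ that is orthogonal to no element of $W_0$. As $W$ projects injectively to $N$, there is $z\in N_\Q$ with $(z,w)=(\omega,w)$ for all $w\in W$. Subtract a multiple of $f$ to make $z$ isotropic, and multiply it by a positive integer to make it integral. Put $k_0=(z,f)>0$ and $P=2jk_0m$.

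Let $v\in P^2(N\cap\langle z,f\rangle^\perp)$, and let $M$ be a power of $P$ that is large compared with $v$. Put
$$g=E(h,v+Mz),\qquad e'=g(e)=e+v+Mz-\tfrac12v^2h,\qquad k=(e',f)=Mk_0.$$
Let $X'$ be the Tate-Shafarevich twist on which $e'$ is algebraic. It is projective since $(e'+f)^2>0$. We have $g^{-1}(f)=kh+f$. So it suffices to show that, for a suitable $v$, changing the marking by $g^{-1}$ makes $X'$ good.

We first consider the walls. An integer dividing $e'$ in $\Lambda/W$ divides $k$, so its prime factors divide $P$. As $e'\equiv e$ modulo $P^2$, the largest such integer is $j$. Since $\NS(X')/W$ has rank one, we get $j\NS(X')\subset\Z e'+W$.

Let $w\in\NS(X')$ be a wall class that is positive on the K\"ahler cone, and suppose that $(w,e')\leq 0$. Write $jw=ie'+w'$ with $w'\in W$. Then $i\geq 0$ because $f$ is nef, and
$$-j^2C\leq 2i(e',w')+w'^2<0$$
with both summands non-positive. So $w'\in W_0$. Now $(e',w')=M(z,w')+O(1)$, uniformly for $w'\in W_0$, and $(z,w')$ is a non-zero integer. For large $M$ this forces first $(z,w')<0$ and then $i=0$. Thus $w\in W$, and $w$ is negative on the K\"ahler cone of $X$. But $w$ is an algebraic wall class on every Tate-Shafarevich twist, so its sign on the K\"ahler cone is constant in that family. This contradiction shows that $(w,e')>0$. Hence $e'$ is nef and is orthogonal to no wall class in $\NS(X')$.

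It remains to control the reduced period. Let $\zeta$ be the component of $\sigma$ in $(N\cap\langle z,f\rangle^\perp)_\C$. This lattice is Lorentzian and $(\mathrm{Im}\,\zeta)^2>0$. In the new marking, the reduced period of $X'$ is the isotropic vector of the form $\zeta-v-Mz+uf$, so $u=(\zeta-v)^2/2Mk_0$. Dividing by $u$, we find that its tube domain coordinate at the cusp $z$ is $M\zeta_v$, where
$$\zeta_v=2k_0\frac{\zeta-v}{(\zeta-v)^2}.$$
At this cusp $F$ has a Fourier expansion, with exponents $\lambda$ in the intersection of a lattice and the closed positive cone. For $y$ in a dense open subcone, $(\lambda,y)$ attains its minimum over the exponents that occur at exactly one of them. If $\mathrm{Im}\,\zeta_v$ lies in this subcone, then that term dominates and $F(M\zeta_v)\neq 0$ for large $M$.

Let $v$ tend to infinity along a non-isotropic line. Then $v^2\,\mathrm{Im}\,\zeta_v$ tends to $2k_0$ times the reflection of $\mathrm{Im}\,\zeta$ in $v^\perp$. The lines spanned by these reflections are dense among all positive lines. So a suitable $v$ exists.
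\end{proof}

\subsection{A locally free kernel}

\begin{proposition}
\label{bundle}
Let $l>C$ be an integer with $l\mu_0\in\Lambda$. Let $w\in\Lambda$ have divisibility prime to $l$, with $w^2\equiv(l\mu_0)^2$ modulo $2l$, and put $\mu=w/l$. Let $Z\in\M$ be projective, with an ample real class $\omega$ such that $\omega^\perp\cap\NS(Z)=0$. Then there is a projective deformation $Y$ of $Z$ and a twisted vector bundle $\E$ on $Z\times Y$ such that
\begin{enumerate}
\item the transform $\Phi_\E:\D(Y,b_Y)\rightarrow\D(Z,\mu^{0,2})$ is an isogeny, governed by an isometry that sends $\beta$ to $\pm l\exp(\mu)\alpha$,
\item every $\E_y$ is modular and hyperholomorphic for $\omega$, and $\ch(\E_y)$ does not depend on $\omega$.
\end{enumerate}
\end{proposition}

\begin{proof}
{\em Construction.} Choose an isotropic $x_1\in N$ of divisibility one. Then $e_1=lh+x_1$ is isotropic of divisibility one. The lattice $\langle e,e_1\rangle$ is primitive and all squares in it are divisible by $2l$, so it contains no wall class. Let $X_1\in\M$ be very general with this N\'eron-Severi lattice and with $e$ and $e_1$ nef. It is good, and it is also good for a marking that takes $e_1$ to $e$. Corollary~\ref{good} gives isogenies
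$$\D(Z_1,b_1)\stackrel{\Phi_1}{\longrightarrow}\D(X_1)\stackrel{\Phi_2}{\longleftarrow}\D(Y_1,b_2)$$
for the two fibrations. The class $e+e_1$ is ample, so fibres of the two fibrations meet in finite sets. Two Cohen-Macaulay sheaves of codimension $n$ with such supports have Ext groups only in degree $n$. So the kernel $\E$ of the isogeny $\Phi_1^R\Phi_2[-n]$ is a twisted vector bundle. By Lemma~\ref{psi}, the isometry governing it sends $\beta$ to
$$\pm\psi(e_1)=\pm l\exp(w_1/l)\alpha,\qquad w_1=l\mu_0+\epsilon(x_1-(\nu,x_1)e).$$

{\em Chern classes.} Write $\mu(\E)=\mu_Z+\mu_Y$. The transform of a point has non-zero rank, so by~(\ref{powers}) its Mukai vector is a multiple of $\exp(\mu_Z)$. The analogous statement holds for the adjoint. Hence the correspondence $\ch(\E)\exp(-\mu(\E))\sqrt{\mathrm{td}}$ is governed by an isometry which exchanges the lines $\Q\alpha$ and $\Q\beta$. This restricts to an isometry $\phi:H^2(Y_1,\Q)\rightarrow H^2(Z_1,\Q)$.

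The correspondence is a Hodge class, so $\phi$ is a Hodge isometry. It is invariant under the diagonal action of $\mathfrak{so}(H^2)$ defined by $\phi$, and hence so is $c_2({\mathcal E}nd\,\E)$. The fibre classes of $Y_1$ and $Z_1$ both correspond to $\pm\beta\in\widetilde H(X_1)$, and are orthogonal to $\mu_Y$ and $\mu_Z$. So we can choose the sign of $\phi$ to match them. Both manifolds have Picard rank two, so $\phi$ matches the ample classes near the fibre classes.

{\em Stability.} For general $y$ we have $\E_y=\Phi_1^R(L)[-n]$, where $L$ is a line bundle on a smooth fibre $T$ of the second fibration. The restriction of $\E_y$ to a general fibre $(Z_1)_t$ is a sum of line bundles of degree zero, indexed by $T\cap(X_1)_t$. By Lemma~\ref{splitting} they are pairwise non-isomorphic as equivariant line bundles for the group $K$ of $\Phi_1$. Since $T$ is irreducible, monodromy permutes them transitively. A saturated invariant subsheaf of degree zero on the fibres restricts to a monodromy invariant partial sum. So $\E_y$ satisfies the hypothesis of Lemma~\ref{suitable}(1).

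The same is true of the restriction of $\E$ to a general slice $\{z\}\times Y_1$. The two components of the slope of a subsheaf of $\E$ can be read off on general slices. The proof of Lemma~\ref{suitable}(1) therefore shows that $\E$ is polystable for $(\omega_1,\phi^{-1}\omega_1)$, when $\omega_1$ is ample and close to the fibre class. We take $\omega_1$ on an irrational ray. By Theorem~\ref{verbitsky}, $\E$ is hyperholomorphic.

{\em Deformation.} Since $(\mu_0,N)\subset\Z$, the vector $w_1$ satisfies the same hypotheses as $w$. Let $u$ be a primitive isotropic vector in a hyperbolic plane orthogonal to $w$. Then $w+lu$ has divisibility one and square $w^2$, so by (b) it is equivalent to $e+\frac12w^2h$. The same applies to $w_1$. After changing the marking of $Z_1$ by a monodromy operator, we may therefore assume that $w_1\equiv w$ modulo $l\Lambda$.

There is a chain of twistor lines in $\M$, meeting at manifolds with trivial Picard group, that begins with the line of $(Z_1,\omega_1)$ and ends with that of $(Z,\omega)$ (see Section 5 of~\cite{markman24}). We deform $Y_1$ along with $Z_1$, using $\phi$ to match the hyperk\"ahler structures. At a point where two lines meet, both K\"ahler cones equal the positive cones. All subsheaves of $\E$ have the same $\mu$ there, so $\E$ is polystable for every K\"ahler class. By Theorem~\ref{verbitsky}(1), $\E$ deforms along the whole chain. We arrive at a hyperholomorphic bundle on $Z\times Y$, and $Y$ is projective because $\phi$ is a rational Hodge isometry.

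We must check that the transform is still an isogeny; compare~\cite{kk}. Let $g\in G_Z$, and let $r_{g'}$ be the multiplicity of $g'$ in $Q=\Phi_\E^Rg\Phi_\E$ at the start of the chain. By Theorem~\ref{verbitsky}(2), the dimensions of $\Ext^*(\E_y,g_*\E_{y'})$ and of $\Hom(Q,g')=\Hom(g\Phi_\E,\Phi_\E g')$ are constant along the chain. So Lemma~\ref{graphs} applies at the end of the chain, and there are natural maps $Q_{g'}\rightarrow\OO_{\Gamma_{g'}}^{\oplus r_{g'}}$. They are surjective, because a non-zero morphism $g\Phi_\E\rightarrow\Phi_\E g'$ is parallel and so is non-zero on every slice $Z\times\{y\}$. The sum of the generic lengths of the $Q_{g'}$ is determined by $\ch(Q)$, so it equals $\sum r_{g'}$. As the $Q_{g'}$ are pure, these surjections are isomorphisms.

Finally we tensor $\E$ by the twisted line bundle of class $(w-w_1)/l$. The Mukai vector of $\E_y$ is now a multiple of $\exp(\mu)$, so $\E_y$ is modular.
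\end{proof}

\subsection{The dual fibration}

\begin{theorem}
\label{main}
Let $X\rightarrow B$ be any Lagrangian fibration on a projective manifold of $\mathrm{K3}^{[n]}$, $\mathrm{Kum}_n$, or {\rm OG10} type, and let $d$ be the divisibility of its fibre class $f$. Let $a$ be a rational twist, and let $c=r/s$ with $s>0$ and $\gcd(r,sd)=1$.

Then there are a Lagrangian fibration $Y\rightarrow B$ on a projective manifold of the same type, a subgroup $K\subset G_Y$ acting over $B$, and a gerbe $\gamma$ on $\check X=[Y/K]$, together with a twisted maximal Cohen-Macaulay sheaf $\U$ on $X\times_B\check X$, flat over both factors, which induces an equivalence
$$\D(\check X,\gamma)\stackrel{\cong}{\longrightarrow}\D(X,a).$$

For general $t$, $\check X_t$ is the moduli space of simple semi-homogeneous bundles of slope $c\theta$ on $X_t$, and $\U$ restricts to a universal bundle. If these bundles have rank $\rho$ then $|K|=(\chi\rho/s^n)^2$. In particular, if $c$ is an integer then $\check X_t=\Pic^{c\theta}X_t$ and $|K|=\chi^2$.
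\end{theorem}

\begin{proof}
By Lemmas~\ref{splitting} and~\ref{general_fibre}, we must construct a Poincar\'e sheaf of slope $c$ and compute $|K|$. By Proposition~\ref{twisting} we may take $a=0$ and replace $X$ by a projective Tate-Shafarevich twist. Choose $m>C$ with $m\mu_0\in d\Lambda$. By Proposition~\ref{second} we may assume that $X$ is good and $f=kh+x$, with $m$ dividing $k$. Let $\Phi:\D(Z,b)\rightarrow\D(X)$ be the transform of Corollary~\ref{good}, with kernel $\U^1$ and group $K_1$. It belongs to the fibration defined by $e$.

{\em The bundles on $Z$.} Put $l=sk$. Lemma~\ref{psi} gives
$$\psi(sf+r\beta)=\epsilon l\exp(w/l)\alpha,\qquad w=l\mu_0+\epsilon s(x-(\nu,x)e)+re.$$
We have $(w,e)=0$ and $w^2=(l\mu_0)^2+2\epsilon ls(\mu_0,x)$. Modulo $l$, the pairing of $w$ with $N$ takes the value $sd$. Since $d$ divides $q$, we also have $(w,h)\equiv r$ modulo $sd$. A prime dividing both $l$ and the divisibility of $w$ would therefore divide $sd$ and $r$. So $w$ satisfies the hypotheses of Proposition~\ref{bundle}.

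Put $\mu=w/l$. Applying $\Phi^R$ to a semi-homogeneous bundle of slope $c\theta$ on a smooth fibre of $X\rightarrow B$ gives a $b$-twisted complex whose Mukai vector is a non-zero multiple of $\exp(\mu)$. Hence $\mu^{0,2}=b$.

Apply Proposition~\ref{bundle} to $Z$, with a general ample class $\omega_{\delta_0}=e+\delta_0\omega$ for which $\delta_0$ is as small as Lemma~\ref{suitable}(2) requires. We obtain $Y$ and $\E$ such that every $\E_y$ is hyperholomorphic for every $\omega_\delta$ with $0<\delta\leq\delta_0$. Let $\mathcal R$ be the kernel of the isogeny $\Phi\Phi_\E[n]$.

{\em Each ${\mathcal R}_y$ is a sheaf.} The sheaf $\U^1$ is flat over $X$ with $n$-dimensional fibres. So ${\mathcal R}_y$ has Tor-amplitude in $[-n,0]$. Let $L$ be a line bundle on $X$, sufficiently ample with respect to ${\mathcal R}_y$ and $\U^1$. The direct image $E$ of $\U^1\otimes L$ on $Z$ is a twisted vector bundle, and
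\begin{equation}
\label{test}
H^0(X,{\mathcal H}^i({\mathcal R}_y)\otimes L)=H^i(X,{\mathcal R}_y\otimes L)=H^{n+i}(Z,\E_y\otimes E).
\end{equation}

We have $E^\vee=\Phi^R(L^{-1})$, so $H^2(Z,{\mathcal E}nd\,E)^{K_1}=H^2(X,\OO)$ is one-dimensional. Its trace-free part therefore vanishes, and the $K_1$-equivariant bundle $\PP(E)$ extends over all small deformations of $Z$. So $c_2({\mathcal E}nd\,E)$ stays of Hodge type under all of them, and $E$ is modular. On a general fibre, $E$ is pulled back from the Mukai transform of an ample line bundle, which is a stable bundle on $Z_t/K_1$ of negative slope. By Lemma~\ref{suitable}(1) and Theorem~\ref{verbitsky}(1), $E$ is hyperholomorphic for $\omega_\delta$ when $\delta$ is small.

Thus the untwisted bundle $\E_y\otimes E$ is hyperholomorphic for all small $\delta$. Since $(\mu,e)=0$ and $(\mu(E),e)<0$, its $\omega_\delta$-degree is negative for small $\delta$. By Theorem~\ref{verbitsky}(3) the groups~(\ref{test}) vanish for $i<0$. So ${\mathcal R}_y$ is a sheaf, for every $y\in Y$, and $\mathcal R$ is a sheaf flat over $Y$.

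{\em The support.} The transform of $\mathcal R$ is governed by an isometry sending $\beta$ to $sf+r\beta$. By~(\ref{powers}) and~(\ref{schur}), the Mukai vector of ${\mathcal R}_y$ is a non-zero multiple of $f^n\exp(\lambda)$ with $(\lambda,f)=c$. The same holds for $\ch({\mathcal R}_y)$, as the Todd class is trivial on a smooth fibre. So ${\mathcal R}_y$ has codimension $n$. Its projective dimension is at most $n$, so it is Cohen-Macaulay. Since $f^{n+1}=0$, the class $f$ has degree zero on its support. Hence ${\mathcal R}_y$ is supported on finitely many fibres of the original fibration $X\rightarrow B$.

By Lemma~\ref{splitting}, $\mathcal R$ is a sum of translates of a sheaf $\U$ whose transform $\Phi_0$ satisfies~(\ref{monad}) for some $K$. Everything in the previous paragraph holds for $\U$ as well. For general $y$ the sheaf $\U_y$ is simple, so it is scheme-theoretically supported on one fibre. The image of the support of $\U$ in $B\times Y$ is finite over $Y$, and by flatness all its components dominate $Y$. It is therefore finite and birational over $Y$, hence the graph of a $K$-invariant morphism $Y\rightarrow B$. By flatness again, $\U$ is a sheaf on $X\times_BY$.

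As $\Phi_0$ induces an equivalence with $[Y/K]$, the inverse transform of a point of $X$ has non-empty connected support in $Y/K$. For a point of a smooth fibre $X_t$ this support is $Y_t/K$. So $Y\rightarrow B$ is surjective, and its Stein factorization $Y\rightarrow B'\rightarrow B$ satisfies $B=B'/K$. Here $B'\cong\PP^n$ by (c), and no element of $K$ acts on it as a reflection by (d). Since the quotient is smooth, $K$ acts trivially on $B'$. So $Y\rightarrow B$ is a Lagrangian fibration. The sheaf $\U$ is flat over $Y$ with Cohen-Macaulay fibres of dimension $n$, so it is a Poincar\'e sheaf of slope $c$.

Finally, applying~(\ref{schur}) to the class of a point gives
$$\rho\,(f+c\beta)^n=\pm\sqrt{|K|}\,(sf+r\beta)^n/\chi,$$
which is the formula for $|K|$.
\end{proof}

\begin{remark}
For Kummer type and $s$ divisible by $n+1$, we have $\rho=s^n/(n+1)$ by~\cite{mukai78}. So $K$ is trivial, and $X$ also has relative twisted Fourier-Mukai partners which are manifolds.
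\end{remark}

The next corollary was proved in~\cite{sawon} for compactified Jacobians of certain integral genus two curves.

\begin{corollary}
\label{fibres}
In Theorem~\ref{main}, for every $t\in B$ the restriction of $\U$ induces an equivalence $\D(\check X_t,\gamma)\cong\D(X_t)$ of the scheme-theoretic fibres.
\end{corollary}

\begin{proof}
The inverse of $\U$ is a shift of its dual on $X\times_B\check X$, which is again maximal Cohen-Macaulay. Both sheaves are flat over both factors, so their restrictions define functors of bounded derived categories. Both fibrations are flat, so convolution commutes with restriction to $t$. The restricted kernels are therefore mutually inverse. The twist $a$ vanishes on $X_t$.
\end{proof}

\begin{corollary}
\label{beauville_mukai}
Let $H$ be an ample line bundle on a K3 surface, not necessarily primitive. Let $X\rightarrow|H|$ be the moduli space of stable sheaves with primitive Mukai vector $(0,H,k)$, for a generic polarization. Then the Jacobian of degree $-k$ of the general curve in $|H|$ has a smooth projective symplectic compactification $Y\rightarrow|H|$, such that the Poincar\'e bundle extends to a twisted maximal Cohen-Macaulay sheaf on all of $X\times_{|H|}Y$ inducing an equivalence $\D(Y,\gamma)\cong\D(X)$.
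\end{corollary}

\begin{proof}
Take $a=0$ and $c=1$. A line bundle $L$ of degree $-k$ on a smooth curve defines the theta divisor $\{{\mathcal F}\,|\,h^0({\mathcal F}\otimes L)>0\}$ on the corresponding fibre of $X$. This identifies the relative Jacobian of degree $-k$ with $\Pic^\theta(X/B)$ over the smooth curves.
\end{proof}

\begin{remark}
The argument starts from one locally complete family of fibrations for which the duality is known, namely that of Proposition~\ref{models}. We know of no such family of OG6 type, and that case remains open. We have also not treated slopes whose numerator has a common factor with $d$.
\end{remark}

\end{document}
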